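\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\dm}{d_{\max}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Localization for the Bernoulli displacement model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\medskip
{\sl We prove spectral and dynamical localization near the bottom of the spectrum for the multi-dimensional random displacement model with discrete displacements, including the Bernoulli case in which every bubble sits in a corner of its cell. The single-site potential has one sign, and a countable set of coupling constants is excluded. There is no monotonicity and no continuous variable to average over. We replace them by a property which may be called ``every wave feels the bubbles''. We also show that the Lifshitz exponent is $d/2$.}

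\section{Introduction}

The {\it random displacement model} (RDM) is the operator
\begin{equation}\label{H}
H_\omega=-\Delta+V_\omega,\qquad V_\omega(x)=\lambda\sum_{i\in\Z^d}q(x-i-\omega_i)
\end{equation}
in $L^2(\R^d)$. The ``bubble'' $q$ is supported in $[-r,r]^d$. The displacements $\omega_i$ are i.i.d.\ with a law $\mu$ on $[-\dm,\dm]^d$, where $\dm=\frac12-r$. Klopp, Loss, Nakamura and Stolz \cite{KLNS} proved localization at low energy when $\mu$ has a smooth density near the corners of this cube. We treat the opposite extreme. The simplest case of our result is the following.

\begin{theorem}\label{special}
Let $d\ge2$ and $r<1/4$. Let $q$ be continuous, radial, positive in the open ball of radius $r$ and zero outside it. Let each $\omega_i$ be uniformly distributed on the $2^d$ corners $(\pm\dm,\dots,\pm\dm)$. Then, for all but countably many $\lambda\in\R$, the operator $H_\omega$ is spectrally and dynamically localized near the bottom of its spectrum.
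\end{theorem}

The earlier localization results for the RDM in $d\ge2$, namely \cite{K}, \cite{GhK} and \cite{KLNS}, all obtain a Wegner estimate by averaging over a continuous displacement. To our knowledge, discrete displacements have been treated only in $d=1$, by transfer matrices \cite{DSS}.

For the Anderson model, Bernoulli variables were handled in the continuum by Bourgain and Kenig \cite{BK}, see also \cite{GK}, and on the lattice in \cite{DS,LZ,LLZ}. These proofs use that raising one variable raises every eigenvalue. Unique continuation then says by how much, and Sperner's lemma or a generalization of it turns this into a probability bound. In the RDM, moving a bubble from $a$ to $b$ shifts an eigenvalue by roughly $\lambda\int(q(\cdot-b)-q(\cdot-a))u^2$. This has no sign, and it may vanish however large the eigenfunction $u$ is. The monotonicity found in \cite{KLNS} concerns the bulk of $u$. With discrete variables one has to work in the exponentially small tails, where it is not available.

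Our assumptions are as follows.
\begin{itemize}
\item[(A1)] $d\ge2$ and $r<1/4$. The function $q\ge0$ is continuous, supported in $[-r,r]^d$ and even in each coordinate. The set $\{q>0\}$ is non-empty and connected. The coupling $\lambda\ne0$ may have either sign.
\item[(A2)] The support of $\mu$ is a finite set $\cS=S_1\times\dots\times S_d$, where $\{\pm\dm\}\subset S_k\subset[-\dm,\dm]$. The weights are arbitrary.
\end{itemize}
Let $E_0(a)$ be the lowest Neumann eigenvalue of $-\Delta+\lambda q(\cdot-a)$ on the unit cube. By \cite{BLS1}, $E_0(a)$ is minimal exactly at the corners, and its minimum $E_0$ is the bottom of the almost sure spectrum.

\begin{theorem}\label{main}
Assume (A1). There is a countable set $\mathcal X\subset\R$, depending only on $q$ and $r$, such that for every $\lambda\notin\mathcal X$ and every $\mu$ satisfying (A2) the following holds for some $\delta>0$. Almost surely, $H_\omega$ has pure point spectrum in $I=[E_0,E_0+\delta]$ with exponentially decaying eigenfunctions. Moreover, for every $p>0$ and every compact $\mathcal K\subset\R^d$,
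\begin{equation}\label{dl}
\E\Big(\sup_{|g|\le1}\big\||X|^pg(H_\omega)\chi_I(H_\omega)\chi_{\mathcal K}\big\|\Big)<\infty .
\end{equation}
\end{theorem}

This follows by multiscale analysis from a Wegner estimate. Let $H_{\omega,L}$ be the restriction of $H_\omega$ to $(-L-\frac12,L+\frac12)^d$ with periodic boundary conditions.

\begin{theorem}\label{wegner}
In the setting of Theorem~\ref{main}, let $\beta=1/4000$. For every $p>0$, all sufficiently large $L$ and all $E$ with $|E-E_0|\le2\delta$,
\[
\PP\big(\operatorname{dist}(\sigma(H_{\omega,L}),E)<e^{-L^\beta}\big)\le L^{-p}.
\]
\end{theorem}

Section~\ref{sec:feel} contains the deterministic core. We show that a decaying solution always responds to some local rearrangement of the bubbles. For fast decay this comes from a sampling argument and the sign of $q$. For a bounded decay rate it comes from a Liouville theorem, whose proof rests on reflection positivity in the sense of \cite{FILS}. Only this step needs $\lambda\notin\mathcal X$.

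Section~\ref{sec:lif} proves Lifshitz tails with exponent $d/2$. The exponent $1/2$ was obtained in \cite{KN,KLNS}, and both papers leave $d/2$ as a conjecture.

Section~\ref{sec:weg} proves the Wegner estimate by a counting argument which needs no sign. As in \cite{BK}, the estimate is proved inside the induction on scales and uses quantitative unique continuation. The idea of removing resonant levels one at a time, using sites at increasing distances, is due to Imbrie \cite{I}, who applied it to the lattice Anderson model with many-valued disorder. Section~\ref{sec:concl} closes the induction and says what remains open.

\section{Every wave feels the bubbles}\label{sec:feel}

\subsection{Defects and scattering}

We write $|x|$ for the maximum norm, $|x|_2$ for the Euclidean norm and $B_s$ for the Euclidean ball of radius $s$ about $0$. The {\it cell} of a site $i\in\Z^d$ is the unit cube centred at $i$. Its indicator is $\chi_i$, and $\|u\|_i=\|\chi_iu\|$. The cube $\Lambda_L(x)$ is the union of the cells with $|i-x|\le L$. We put
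\[
q_{i,a}=\lambda q(\cdot-i-a),\qquad \|u\|_{i,a}^2=\int|q_{i,a}||u|^2,\qquad w_i(u)=\max_{a\in\cS}\|u\|_{i,a}.
\]
Energies satisfy $|E-E_0|\le1$. Solutions are real, except for Floquet solutions. Constants may depend on $d,q,\lambda,\mu$. Interior elliptic estimates are used without comment.

We use two standard tools. The first is the Combes--Thomas estimate: if $H\ge E+g$ with $0<g\le1$, then
\begin{equation}\label{CT}
\|\chi_i(H-E)^{-1}\chi_j\|\le Cg^{-1}e^{-c\sqrt g|i-j|}.
\end{equation}
The second is the unique continuation estimate of \cite{BK}, in the form given in \cite[Section 3.2]{BKl}. Let $b$ be a ball of fixed small radius centred at $x_0$. Suppose that the cell $i$ lies within Euclidean distance $Q\ge2$ of $x_0$, and that $\Omega\supset x_0+B_{7Q}$. Then for real $u\in H^2(\Omega)$,
\begin{equation}\label{UC}
\|u\|_{L^2(b)}+\|(H-E)u\|_{L^2(\Omega)}\ge\|u\|_i\exp\Big(-C\log Q\Big(Q^{4/3}+\log\frac{\|u\|_{L^2(\Omega)}}{\|u\|_i}\Big)\Big).
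\end{equation}

Two cells with a common face form a {\it defect} unless their bubbles sit in corners and are mirror images in that face.

\begin{lemma}\label{gap}
Let $P$ be a rectangular union of cells with sides at most $s$ which contains $n$ disjoint defects. Then the Neumann restriction of $H_\omega$ to $P$ is at least $E_0+c\,n\,s^{-d-2}$.
\end{lemma}

\begin{proof}
Let $u\in H^1(P)$. Let $\varphi_i>0$ be the normalized Neumann ground state of the cell $i$, let $m_i=\ip{\varphi_i}u$, and let $e_i\ge0$ be the form of $H_\omega-E_0$ on that cell, evaluated at $u$. Then
\[
\|u-m_i\varphi_i\|_{H^1}^2+(E_0(\omega_i)-E_0)|m_i|^2\le Ce_i .
\]
By the trace theorem, $\|m_i\varphi_i-m_j\varphi_j\|^2\le C(e_i+e_j)$ on the common face of two neighbours. If they do not form a defect, the two traces coincide, so $|m_i-m_j|^2\le C(e_i+e_j)$.

For a defect we have $|m_i|^2+|m_j|^2\le C(e_i+e_j)$. This is clear if one of the bubbles is not in a corner. If both are, the traces of $\varphi_i$ and $\varphi_j$ are linearly independent. Otherwise they would glue to a Neumann ground state of energy $E_0$ on the pair, and for $r<1/4$ this forces mirror images \cite[proof of Theorem 2.3(b)]{BLS2}.

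Let $\bar m$ be the mean of the $m_i$. The discrete Poincar\'e inequality gives $\sum|m_i-\bar m|^2\le Cs^2\sum e_i$. Summing over the defects gives $n|\bar m|^2\le Cs^2\sum e_i$. Hence $\|u\|^2\le Cs^{d+2}n^{-1}\sum e_i$.
\end{proof}

Suppose that a change of finitely many displacements adds $U$ to the potential. Let $G$ and $G'$ be the resolvents before and after the change, at a fixed real energy. The {\it scattering operator} of the change is
\[
T=U-UG'U=U(1+GU)^{-1},\qquad\text{so that}\qquad G'=G-GTG .
\]
If $u$ solves the old equation, then $u'=u-GTu=u-G'Uu$ solves the new one, and $Tu=Uu'$. We regard $\ip u{Tu}$ as the response of $u$ to the change. Let a change with operator $T_1$ be followed by a second one, with operator $T_{2|1}$ relative to the changed medium, and let $T_{12}$ belong to the total change. Computing the final resolvent in two ways gives
\begin{equation}\label{add}
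\ip v{T_{12}u}=\ip v{T_1u}+\ip{v'}{T_{2|1}u'},
\end{equation}
where $u'=u-GT_1u$ and $v'=v-GT_1v$.

\subsection{A Liouville theorem}\label{sec:liou}

We single out the first axis; the others are treated in the same way. Let $\varsigma$ be $4$-periodic with $\varsigma(0)=\varsigma(1)=1$ and $\varsigma(2)=\varsigma(3)=-1$. Define a reference configuration by
\[
\omega^\circ_i=\dm\big((-1)^{i_1},\varsigma(i_2),(-1)^{i_3},\dots,(-1)^{i_d}\big).
\]
It is periodic under $\Gamma=2\Z\times(4\Z)^{d-1}$ and has a defect in each period cell. In this subsection we shift $x_1$ by $\frac12$, so that all planes $x_1\in\Z$ are mirror planes. Let $\theta_1$ be the reflection in $x_1=0$, and let $\theta_2$ be the reflection in the mirror plane $x_2=\frac32$.

Put $H^\circ=H_{\omega^\circ}$ and $G^\circ=(H^\circ-E_0)^{-1}$. A {\it modification} moves finitely many bubbles to other corners. By Lemma~\ref{gap} and \eqref{CT}, the resolvent at $E_0$ exists and decays exponentially, for $H^\circ$ and for each modification. Call a solution of $(H^\circ-E_0)u=0$ on $\R^d$ {\it blind} if $\ip u{Tu}=0$ for every modification.

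\begin{theorem}\label{liouville}
For $\lambda$ outside a countable set, there is no blind solution $u\ne0$ with $|u|\le Ce^{-\kappa x_1}$ on $\R^d$ for some $\kappa\ge0$.
\end{theorem}

We take $\mathcal X$ to be the union of these sets over the $d$ axes, together with $0$. The first ingredient holds for every $\lambda\neq0$.

\begin{lemma}\label{mirror}
Let $\theta\in\{\theta_1,\theta_2\}$ and let $u\ne0$ be a solution on $\R^d$. Then $\ip{\theta u}{Tu}\ne0$ for some modification.
\end{lemma}

\begin{proof}
Suppose not. Take a cell $j$ far from the mirror and move its bubble from the corner $a$ to a corner $b$. The scattering operator $T_0$ of this move is bounded uniformly in $j$. Put $F=\chi_jG^\circ\theta\chi_j$. On a half-space, $2G^\circ\theta$ is the Neumann resolvent minus the Dirichlet resolvent, so $F\ge0$. Also $\|F\|\to0$ as $j$ recedes from the mirror.

Let $T$ belong to this move together with its mirror image. Put
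\[
Z=F^{1/2}T_0F^{1/2},\qquad v_1=F^{1/2}T_0u,\qquad v_2=F^{1/2}T_0\theta u .
\]
Identifying the two cells by $\theta$, we have $T=T_0\big(1+\big(\begin{smallmatrix}0&F\\F&0\end{smallmatrix}\big)T_0\big)^{-1}$. Expanding gives
\[
\ip{\theta u}{Tu}=2\ip{\theta u}{T_0u}+2\ip{v_2}{Z(1-Z^2)^{-1}v_1}-\sum_{k=1,2}\ip{v_k}{(1-Z^2)^{-1}v_k}.
\]
The left side and the first term on the right vanish by assumption. As $\|Z\|$ is small, $v_1=0$. Hence $\phi=G^\circ T_0u$ vanishes on the mirror cell.

The cubes $A=j+a+[-r,r]^d$ and $A'=j+b+[-r,r]^d$ are disjoint because $r<1/4$. By unique continuation $\phi=0$ outside $A\cup A'$, so $\phi|_A\in H^2_0(A)$. In $A$, the function $u$ solves the equation with the bubble, and $u'=u-\phi$ solves the free equation with the same Cauchy data. Green's formula gives $\int_Aq_{j,a}uu'=0$, and therefore
\[
\int_A|\nabla\phi|^2-E_0\phi^2=-\int_Aq_{j,a}u^2,\qquad
\int_A|\nabla\phi|^2+(q_{j,a}-E_0)\phi^2=\int_Aq_{j,a}u'^2 .
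\]
Both left sides are non-negative, since the Neumann operator of the cell is at least $E_0$ whether the bubble is at $b$ or at $a$. One of the right sides is non-positive. So $u$ or $u'$ vanishes on an open set, hence everywhere. As $u-u'$ has compact support, $u=0$, a contradiction.
\end{proof}

Next we need Floquet solutions. Write $x=(x_1,x')$. For $k\in\R^{d-1}$ consider functions with $u(x_1,x'+z')=e^{ik\cdot z'}u(x)$ for $z'\in(4\Z)^{d-1}$. On the half-cylinder $x_1>0$ the form of $H^\circ-E_0$ is equivalent to the squared $H^1$ norm, uniformly in $k$. So boundary data $f\in H^{1/2}$ extend to a unique solution $u_f$ of finite energy, and the form defines an inner product $(f,g)$.

The operator $\mathcal T(k)f=u_f(2,\cdot)$ is compact. The Wronskian of $u_f(x)$ and $\overline{u_g}(2-x_1,x')$ does not depend on $x_1$. Comparing its values at $x_1=0,1,2$ shows that $\mathcal T(k)$ is symmetric, and that $(f,\mathcal T(k)f)$ is the energy of $u_f$ in $x_1>1$, which is positive for $f\neq0$. Hence $\mathcal T(k)$ has an eigenbasis with eigenvalues $e^{-2\kappa_n(k)}$. We denote the corresponding solutions by $u_n$.

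Since $\mathcal T(0)$ preserves positivity, its top eigenvalue $e^{-2\kappa_+}$ gives a positive solution $u_+$ on $\R^d$, comparable to $e^{-\kappa_+x_1}$. We record two facts.
\begin{itemize}
\item[(a)] For a bounded solution $u$ in $\{x_1\ge t\}$, the supremum of $|u|/u_+$ equals its supremum on $x_1=t$.
\item[(b)] A solution on $\R^d$ with $|u|\le Cu_+$ is a multiple of $u_+$.
\end{itemize}
Fact (a) is the maximum principle. For (b), note that $v=u/u_+$ is a bounded solution of a periodic equation without zeroth order term. Suppose that $\pm(v(\cdot+z)-v)$ had a positive supremum for some $z\in\Gamma$. A limit of translates would attain it, and would be constant by the strong maximum principle. This contradicts boundedness. So $v$ is periodic, hence constant.

By (b) the top eigenvalue is simple and $\theta_2u_+=u_+$. Lemma~\ref{mirror} then shows that {\it $u_+$ is not blind}.

Let $h=\theta_1u_+$, normalized by $h(0)=1$. Let $T_*$ belong to moving one fixed bubble in $x_1>0$ to the opposite corner along the first axis, and put $\sigma_*=T_*h$.

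\begin{lemma}\label{generic}
There is a dense set $\mathcal D\subset\R^{d-1}$ such that, for $\lambda$ outside a countable set and all $k\in\mathcal D$, the eigenvalues of $\mathcal T(k)$ are simple and $\int\sigma_*u_n\ne0$ for all $n$.
\end{lemma}

\begin{proof}
At $\lambda=0$ the Floquet solutions are $e_\eta=\exp(-|\eta|_2x_1+i\eta\cdot x')$ with $\eta\in k+\frac\pi2\Z^{d-1}$. The integral $\int qe_\eta$ is real analytic in $\eta\ne0$ and tends to $\int q>0$ as $\eta\to0$. So for almost every $k$ the numbers $|\eta|_2$ are distinct and non-zero, and all $\int qe_\eta$ are non-zero. Let $\mathcal D$ be a countable dense set of such $k$, and fix $k\in\mathcal D$.

The form on the half-cylinder is coercive for all real $\lambda$, including $0$. It is analytic in $\lambda$ because $E_0=E_0(\lambda)$ is. By Rellich's theorem, an eigenvalue $e^{-2\kappa}$ and its eigenfunction can be continued analytically in $\lambda$ as long as $\kappa$ stays bounded.

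To see that it does, write the solution as $e^{-\kappa x_1}P$ with $P$ periodic in $x_1$. Then
\[
(-\Delta+2\kappa\partial_1-\kappa^2+V-E_0)P=0 .
\]
The imaginary part of the free symbol gives $2\kappa\|\partial_1P\|\le C\|P\|$, so $\|P-\theta_1P\|\le C\|P\|/\kappa$. The function $\theta_1P$ solves the adjoint equation. Differentiating in $\lambda$ and pairing with it gives
\[
2\dot\kappa\ip{\theta_1P}{(\kappa-\partial_1)P}=\ip{\theta_1P}{(\dot V-\dot E_0)P}.
\]
Thus $|\dot\kappa|\le C/\kappa$ for large $\kappa$, locally uniformly in $\lambda$. Every branch therefore extends to all of $\R$ and passes through exactly one $e_\eta$ at $\lambda=0$. Two different branches meet only at a discrete set of $\lambda$.

Along each branch, $\int\sigma_*u_n$ is analytic for $\lambda\ne0$. It remains to show that it is non-zero for small $\lambda\neq0$. The gap $g=\inf\sigma(H^\circ)-E_0$ is analytic near $\lambda=0$ and positive for $\lambda\ne0$, so it is at least a power of $|\lambda|$. The ground state transform gives
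\[
\|\chi_jG^\circ\chi_j\|\le C\|\chi_j(-\Delta+g)^{-1}\chi_j\|=O(|\log|\lambda||).
\]
Moreover $h\to1$ locally as $\lambda\to0$, by Harnack's inequality and the classical Liouville theorem. Hence $\lambda^{-1}\int\sigma_*u_n$ converges to a non-zero multiple of $(e^{\pm2\dm|\eta|_2}-1)\int qe_\eta$, which is not zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}]
Let $\lambda$ be as in Lemma~\ref{generic}, and let $u\neq0$ be blind with $|u|\le Ce^{-\kappa x_1}$. If $\kappa\le\kappa_+$, then $u$ is a multiple of $u_+$ by (a) and (b), which is impossible. So $\kappa>\kappa_+$.

For a modification $T$, the scattered wave $\phi=G^\circ Tu$ satisfies $|\phi|\le Ce^{-c|x|}$. Let $v$ be a solution with $|v|\le Ce^{sx_1}$, $s>0$. Green's formula with a cut-off in $t\le x_1\le t+1$ bounds $|\ip v{Tu}|$ by $Ce^{st}$ times the integral of $|\phi|$ over this slab. The part of the slab with $|x'|\ge Ct$ is negligible. Hence, for large $t$,
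\begin{equation}\label{flux}
\ip v{Tu}\ne0\quad\Longrightarrow\quad\sup_{t\le x_1\le t+1}|\phi|\ge c\,t^{1-d}e^{-st}.
\end{equation}

{\it Step 1: $\ip h{Tu}=0$ for every modification.} Suppose this fails for $T$, and let $u'=u-\phi$. By (a) and \eqref{flux}, the non-increasing function $f(t)=\sup_{x_1\ge t}|u'|/u_+$ is finite and at least $ct^{1-d}$ for large $t$. So there are $t_n\to\infty$ with $t_n\geq 2n$ and $f(t_n-n)\le2f(t_n)$. Translate $u'$ by vectors of $\Gamma$ to points where $f(t_n)$ is nearly attained, and normalize. A subsequence converges to a non-zero solution bounded by $Cu_+$, that is, to a multiple of $u_+$. By \eqref{add}, $u'$ has zero response to all further modifications. Far away, the modified resolvent converges to $G^\circ$. So the limit is blind, a contradiction.

{\it Step 2.} By Lemma~\ref{mirror} there is a modification $T_1$ with $\ip{\theta_1u}{T_1u}\ne0$. Let $\phi=G^\circ T_1u$, and let $\kappa'$ be the supremum of all $s$ for which $e^{sx_1}\phi$ is bounded on $x_1>0$. By \eqref{flux}, $0<\kappa'\le\kappa$.

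As a second modification take the translate $T_*^z$ of $T_*$ by a distant $z\in\Gamma$ with $z_1\ge0$. Step~1 and \eqref{add} give
\[
\ip h{T_*^zu}=0,\qquad\ip{h-G^\circ T_1h}{T_{2|1}(u-\phi)}=0 .
\]
Near $z$, both $T_{2|1}-T_*^z$ and $G^\circ T_1h$ are $O(e^{-c|z|})$. Also $T_*^zh=e^{\kappa_+z_1}\sigma_*(\cdot-z)$. Hence, for every $s<\kappa'$,
\[
|\ip{\sigma_*(\cdot-z)}\phi|\le C_se^{-c|z|-sz_1}.
\]

Let $\phi_k=\sum_{z'}e^{-ik\cdot z'}\phi(x_1,x'+z')$. Beyond the support of $T_1$ we can expand $\phi_k=\sum a_nu_n$. Summing the last bound over $z'$, with $s$ close to $\kappa'$, gives
\[
\sum_na_n\Big(\int\sigma_*u_n\Big)e^{-\kappa_n(k)z_1}=O(e^{-\kappa''z_1})
\]
for some $\kappa''>\kappa'$ which does not depend on $k$. For $k\in\mathcal D$, Lemma~\ref{generic} now forces $a_n=0$ whenever $\kappa_n(k)<\kappa''$. Since $\mathcal T(k)$ is self-adjoint, $|\phi_k|\le Ce^{-\kappa''x_1}$ for large $x_1$, uniformly in $k\in\mathcal D$. By continuity this holds for all $k$. Integrating over $k$ contradicts the definition of $\kappa'$.
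\end{proof}

\begin{corollary}\label{slow}
Let $\lambda\notin\mathcal X$ and $N_0>0$. There are $K_0$ and $\eps_0>0$ with the following property. Let $|E-E_0|\le\eps_0$ and $|N|\le N_0$. Let $(H^\circ-E)u=0$ in $\Lambda_{2K_0}(z)$, with $\|u\|_i\le e^{2-N(i-z)_1}\|u\|_z$ there. Then some modification inside $\Lambda_{K_0}(z)$ has $|\ip u{Tu}|\ge\eps_0\|u\|_z^2$.
\end{corollary}

\begin{proof}
Otherwise take counterexamples with $K_0=n$, $\eps_0=1/n$ and $\|u\|_z=1$. After translations, and a reflection if $N<0$, a subsequence converges to a solution excluded by Theorem~\ref{liouville}.
\end{proof}

\subsection{Rapidly decaying solutions}

A solution which decays fast in a direction $e$ should be much larger on the first bubble position of a cell than on the last one. The difficulty is that it may be exponentially small on all bubbles, compared with its size in between.

Fix $r_0\in(0,r)$ such that $q$ does not vanish identically on any of the half-spaces $x_k>r_0$. For $e\in\{\pm e_1,\dots,\pm e_d\}$, call $u$ {\it $\eps$-lopsided} at the site $j$ in the direction $e$ if $w_j(u)>0$ and
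\[
\|1_{\{(x-j)\cdot e\ge r_0-\dm\}}u\|_{j,a}\le\eps\,w_j(u)\qquad\text{for all }a\in\cS .
\]

\begin{lemma}\label{born}
For every $A$ there is $\eps>0$ with the following property. Let $u$ solve $(H_\omega-E)u=0$ in the cell $j$ and be $\eps$-lopsided there. Suppose that, for every value of $\omega_j$, the compression of the resolvent to $\Lambda_1(j)$ has norm at most $A$. Then some change of $\omega_j$ has $|\ip u{Tu}|\ge w_j(u)^2/4$.
\end{lemma}

\begin{proof}
Normalize $w_j(u)=1$. One position has $\|u\|_{j,a}=1$. A corner with $a\cdot e=\dm$ has $\|u\|_{j,a}\le\eps$. As $q$ has one sign, moving the bubble to one of these two positions gives $|\ip u{Uu}|\ge1/3$.

It remains to show that $\ip{Uu}{G'Uu}\to0$ along any sequence with $\eps\to0$. On the connected open set $\{q_{j,a}\ne0\}$ the functions $u$ are locally bounded in $L^2$. Any limit is a solution which vanishes on an open subset, so it is zero. Hence $Uu\to0$ weakly. Since $G'Uu$ is bounded in $H^1$ of the cell, the claim follows.
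\end{proof}

A {\it run} is a sequence of consecutive sites parallel to the axis under consideration. The next lemma is stated for $e=e_1$ and holds equally in the other directions.

\begin{lemma}\label{fast}
Let $C_0>0$ and $C_1\ge4C_0+8$, let $N$ be large, and put $S=N^{5/4}$. Let $(H_\omega-E)u=0$ in $B_{2S}$, with
\[
\|e^{Nx_1}u\|_{L^2(B_{2S})}\le e^{C_0N},\qquad w_0(e^{Nx_1}u)\ge1 .
\]
Let $\mathcal G\subset\Z^d$ meet every run of $\lfloor N^{1/16}\rfloor$ sites in $B_{2S}$. Put $\Phi=Nx_1-C_1N^{-3/2}|x|_2^2$ and $v=1_{B_{2S}}e^\Phi u$. Then there are $j\in\mathcal G\cap B_S$ and $a\in\cS$ with $a_1=-\dm$ such that
\begin{equation}\label{half}
\|1_{\{x_1\le j_1-\dm\}}v\|_{j,a}\ge N^{-d}\max_iw_i(v)\ge N^{-d}/2 .
\end{equation}
In particular, $u$ is $e^{-r_0N/2}$-lopsided at $j$, and $w_j(u)\ge e^{-2NS}$.
\end{lemma}

\begin{proof}
Put $\eta=C_1N^{-3/2}$, $|v|_a^2=\sum_i\|v\|_{i,a}^2$ and $\mathcal N=\max_a|v|_a\ge1/2$.

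{\it Removing the potential.} The commutator of the symmetric and the antisymmetric part of $e^{-\Phi}(-\Delta-E)e^\Phi$ is $8\eta(-\Delta+|\nabla\Phi|_2^2)$. Hence
\[
\|e^{-\Phi}(-\Delta-E)e^\Phi f\|^2\ge2\eta N^2\|f\|^2\qquad\text{for }f\in C_0^\infty(B_{2S}).
\]
By duality there is a solution of $(-\Delta-E)u_1=-V_\omega u$ in $B_{2S}$ with
\[
\|e^\Phi u_1\|\le CN^{-1/4}\|V_\omega v\|\le CN^{-1/4}\mathcal N .
\]
The function $f=e^{Nx_1}(u-u_1)$ has norm at most $e^{CN}$ in $B_{2S}$. It satisfies $Pf=0$, where $P=-\Delta+2N\partial_1-N^2-E$.

{\it The free part varies slowly in $x_1$.} The symbol of $P$ has modulus at least $2N|\xi_1|$. Locally $\|\nabla f\|\le CN\|f\|$. So a cut-off $\chi$ which drops over a distance $D\ge2$ gives
\[
2N\|\partial_1(\chi f)\|\le\|[P,\chi]f\|\le CND^{-1}\|f\| .
\]
Since $P$ commutes with $\partial_1$, we may iterate this with $D=S/(2N)$. We obtain
\[
\|\partial_1^nf\|_{L^2(B_{3S/2})}\le(CN^{-1/4})^ne^{CN}\qquad\text{for }n\le N .
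\]
Now take $\chi$ equal to $1$ on $B_{S/2}$ and supported in $B_S$, with $|\partial_1^n\chi|\le(CN/S)^n$ for $n\le N$. The Gaussian satisfies $|\partial_1^ne^{-\eta|x|_2^2}|\le(C\eta n)^{n/2}\le(CN^{-1/4})^n$ as well. By Leibniz' rule, the $\lfloor N\rfloor$-th $x_1$-derivative of $\chi e^{-\eta|x|_2^2}f$ has norm at most $(CN^{-1/4})^{\lfloor N\rfloor}e^{CN}$. Hence the part of this function with frequencies $|\xi_1|>b:=N^{-1/8}$ has norm at most $1/N$.

Outside $B_{S/2}$ the norm of $v$ is at most $e^{-N}$, by the choice of $C_1$. Altogether,
\[
v=v_0+v_1,\qquad\operatorname{supp}\hat v_0\subset\{|\xi_1|\le b\},\qquad\|v_1\|\le CN^{-1/4}\mathcal N .
\]

{\it Sampling.} Since $b<\pi$, we have $\sum_n|v_0(x_1+n,x')|^2=\int|v_0(s,x')|^2ds$. It follows that $|v_0|_a$ does not depend on $a_1$. As $\cS$ is a product, there is $a\in\cS$ with $a_1=-\dm$ and $|v_0|_a\ge\mathcal N/2$. Put $y_i=\|1_{\{x_1\le i_1-\dm\}}v_0\|_{i,a}$. The same identity, the evenness of $q$ and Plancherel's theorem give
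\[
\sum_iy_i^2=\tfrac12|v_0|_a^2,\qquad\sum_i|y_{i+te_1}-y_i|^2\le b^2t^2\sum_iy_i^2\quad(t\in\Z).
\]
All but a fraction $o(1)$ of the first sum comes from $i\in B_{3S/4}$. For each such $i$, some $i+te_1$ with $0\le t<N^{1/16}$ lies in $\mathcal G$. Since $N^{3/16}b^2\to0$, we get
\[
\sum_{j\in\mathcal G\cap B_S}y_j^2\ge cN^{-1/16}\mathcal N^2 .
\]
The contribution of $v_1$ is $O(N^{-1/2}\mathcal N^2)$, and there are $O(S^d)$ terms. This proves \eqref{half}. The last assertions follow because $\Phi(x)=\Phi(j)+N(x_1-j_1)+O(1)$ on the cell $j$.
\end{proof}

\section{Lifshitz tails}\label{sec:lif}

Let $N(E)$ be the integrated density of states. This section needs no restriction on $\lambda\neq0$.

\begin{theorem}\label{lif}
Assume (A1) and (A2). For small $\eps>0$,
\[
\exp(-C\eps^{-d/2})\le N(E_0+\eps)\le\exp(-c\,\eps^{-d/2}).
\]
\end{theorem}

\begin{proof}
Disjoint pairs of neighbouring cells are defects independently, each with probability at least $1-\max_a\mu(\{a\})>0$. So a cube of side $s$ contains $cs^d$ disjoint defects, except with probability $e^{-cs^d}$. By Lemma~\ref{gap} its Neumann spectrum then lies above $E_0+cs^{-2}$. Neumann bracketing with $s$ a small multiple of $\eps^{-1/2}$ gives the upper bound.

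With probability at least $e^{-Cs^d}$ the cube has no defect. In that case the ground states of the cells glue to a periodic positive solution at energy $E_0$. Cutting it off gives a Dirichlet eigenvalue below $E_0+Cs^{-2}$, and Dirichlet bracketing gives the lower bound.
\end{proof}

The upper bound uses only $r<1/4$, the symmetry of $q$, and that $E_0(a)$ is minimal exactly at the corners. Proposition~3.1 of \cite{KLNS} compares a general $\mu$ with a law supported on the corners. The upper bound therefore also holds under the assumptions of \cite{KLNS}, and improves the exponent in their Theorem~3.5 from $1/2$ to $d/2$.

Call $\Lambda_L(x)$ {\it gapped} if each cube of cells of side $\lceil\log L\rceil$ in it contains a defect. The same argument gives the following.

\begin{corollary}\label{gapped}
The probability that $\Lambda_L(x)$ is not gapped is at most $\exp(-c(\log L)^2)$ for large $L$. If each cube of side $3\lceil\log L\rceil$ in $\Lambda_L(0)$ contains a defect, then $H_{\omega,L}\ge E_0+c(\log L)^{-d-2}$.
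\end{corollary}

\section{A Wegner estimate}\label{sec:weg}

\subsection{The inductive statement}

Put $\gamma=2000$, so that $\beta=1/(2\gamma)$. Let $\alpha=\gamma^{n_1}$ be a power of $\gamma$ with $\alpha\ge1000\gamma(d+1)$. Set
\[
J=4\alpha\gamma,\qquad p_0=4\alpha\gamma d,\qquad\rho_k=\rho_0^{\gamma^k},
\]
where $\rho_0$ is a large integer. Let $G_{L,x}$ be the resolvent at $E$ of $H_\omega$ on $\Lambda_L(x)$ with periodic boundary conditions. We regard this cube as a torus. It is {\it $m$-good} if
\[
\|G_{L,x}\|\le e^{L^\beta},\qquad\|\chi_iG_{L,x}\chi_j\|\le e^{-m|i-j|}\quad\text{whenever }|i-j|\ge L/2 .
\]

\begin{proposition}\label{step}
Let $\lambda\notin\mathcal X$, let $\rho_0$ be large, and let $\rho_0^{-1/4}\le m\le1/2$. There is $\delta_0>0$, and for each integer $J'\ge1$ there is $n_0$, such that the following holds. Let $|E-E_0|\le\delta_0$, $n\ge n_0$ and $\ell=\rho_n$. Suppose that
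\begin{equation}\label{hyp}
\PP\big(\Lambda_{\rho_k}(0)\text{ is not $m$-good}\big)\le\rho_k^{-p_0}\qquad\text{for all }k\le n .
\end{equation}
Then for $\ell^\alpha\le L\le\ell^{\alpha\gamma}$,
\[
\PP\big(\|G_{L,0}\|>e^{L^\beta}\big)\le L^{-p_0J'/(2\alpha\gamma)}+e^{-\ell}.
\]
\end{proposition}

The rest of this section proves this. The proof involves a large integer $k_0$, fixed in Section~\ref{sec:special} independently of $n$ and $J'$. We put $K=2\rho_{k_0-1}^{600}$. Since $\ell$ is large, powers of $L$ are negligible compared with $e^{\ell^\beta}$.

Let $\chi$ be a cut-off which drops from $1$ to $0$ inside the outermost cells of $\Lambda_\ell(x)$. Then $\chi u=G_{\ell,x}(\chi(H-E)u+[H,\chi]u)$. For an $m$-good cube this gives
\begin{equation}\label{gri}
\|u\|_x\le C\ell^de^{-m\ell}\max_{|i-x|=\ell}\|u\|_i+Ce^{\ell^\beta}\|(H-E)u\|_{L^2(\Lambda_\ell(x))}.
\end{equation}

We need the following properties of a site $x$.
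\begin{itemize}
\item It is {\it $k$-good} if $\Lambda_{\rho_k}(x)$ is $m$-good and gapped for every value of $\omega_x$. It is {\it good} if it is $k$-good for all $k\le n$. Goodness depends only on the variables in $\Lambda_\ell(x)$ other than $\omega_x$.
\item It is {\it $0$-regular} if it is $0$-good. It is {\it $k$-regular} if it is $k$-good and the sites of $\Lambda_{\rho_k}(x)$ which are not $(k-1)$-regular can be covered by $J$ cubes of radius $5\rho_{k-1}$.
\item It is {\it strong} if it is $n$-regular and $\Lambda_\ell(x)$ remains $m$-good after any change of $\omega$ inside one cube of radius $K$.
\end{itemize}
Regularity at level $k$ depends on the variables within distance $2\rho_k$. Let $P_k$ be the probability that it fails. By \eqref{hyp}, Corollary~\ref{gapped} and independence, $P_k\le C\rho_k^{-p_0}+(C\rho_k^dP_{k-1})^J$. Hence $P_k\le\rho_k^{1-p_0}$. As $\mu$ has finite support, a site fails to be strong with probability at most $\ell^{d+1-p_0}$.

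We shall use two consequences of these definitions. The first is:
\begin{equation}\label{run}
\begin{gathered}
\text{a run of $\rho_{k-1}^2$ sites which are regular at all levels $k,\dots,n$}\\
\text{contains a good site.}
\end{gathered}
\end{equation}
Indeed, after removing $J$ cubes of radius $5\rho_{k-1}$, there remains a run of $\rho_{k-2}^2$ sites (one site if $k=1$) which are also $(k-1)$-regular. Now repeat.

Second, let $x$ be $k'$-good for $k\le k'\le n$, and let $\Lambda'=\Lambda_{\rho_k/4}(x)$. Then
\begin{equation}\label{nest}
\|1_{\Lambda'}(G_{\ell,x}-G_{\rho_k,x})1_{\Lambda'}\|\le e^{-m\rho_k/2}.
\end{equation}
This follows by applying the cut-off identity to consecutive scales, since $\rho_{k'+1}^\beta=\rho_{k'}^{1/2}$. In particular, at a good site $j$ the resolvent hypothesis of Lemma~\ref{born} holds for $G_{\ell,j}$ with $A=e^{\rho_0^\beta}+1$.

\subsection{Live functions}

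From now on $H$ acts on the torus $\Lambda_L(0)$. Except with probability
\[
(CL^d\ell^{d+1-p_0})^{J'}\le L^{-p_0J'/(2\alpha\gamma)},
\]
the sites which are not strong are covered by $J'$ cubes of radius $5\ell$. We fix such cubes and call them {\it cores}; a union bound over their positions is taken at the end. Put
\[
Y=\ell^{300(d+1)},\qquad s_*=\ell^{2d+2},\qquad\tau=e^{-\sqrt\ell}.
\]
Choose $R=100^js_*Y$, with $0\le j\le J'^2$, so that no two centres of cores have a distance in $(R/10,10R]$. The centres then fall into groups of diameter at most $R/10$, more than $10R$ apart. Pick one representative in each group, and let $\dd(i)$ be the distance from $i$ to the nearest representative $\mathbf c$.

If $\dd(i)\le3R$, call $e\in\{\pm e_1,\dots,\pm e_d\}$ {\it outward} at $i$ if $(i-\mathbf c)\cdot e=\dd(i)$. In that case $\dd(i')\ge\dd(i)+(i'-i)\cdot e$ for $|i'-i|\le R$. For $0\le s\le s_*$ let $t_s=R+sY$, let $\Omega_s$ be the union of the cells with $\dd\ge t_s$, and put
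\[
M_u(t)=\max_{\dd(i)\ge t}\|u\|_i .
\]

Let $\cE_s$ be the following event: for every site $x$ outside the cores, $\Lambda_\ell(x)$ is $m$-good, and $x$ is strong if $\dd(x)\le t_s$. These events decrease with $s$. On $\cE_0$, iteration of \eqref{gri} gives, for $t\ge R/2$ and $t'\ge\ell$,
\begin{equation}\label{decay}
M_u(t+t')\le e^{-mt'/4}M_u(t)+Ce^{\ell^\beta}\|(H-E)u\| .
\end{equation}

A real function $u\in H^2$ is {\it $s$-live} if $(H-E)u$ is supported in $\Omega_s$ and
\[
\|(H-E)u\|<\tau\|u\|_{L^2(\Omega_s)}.
\]
Let $\nu_s(\omega)$ be the largest dimension of a space whose non-zero elements are all $s$-live. It counts the resonances which can still be seen from $\Omega_s$. Clearly $\nu_{s+1}\le\nu_s$. For an $(s+1)$-live $u$ the last term in \eqref{decay} can be absorbed:
\begin{equation}\label{decay2}
M_u(t+t')\le2e^{-mt'/4}M_u(t)\qquad\text{if also }t+t'\le t_{s+1}.
\end{equation}

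\begin{lemma}\label{apriori}
On $\cE_0$ we have $\nu_s\le C\ell^d$. Moreover, for real $u\in H^2$ and integers $R\le t\le2R$,
\begin{equation}\label{obs}
\|u\|\le\exp(\tfrac12Y^{1.35})\big(M_u(t)+\|(H-E)u\|\big).
\end{equation}
\end{lemma}

\begin{proof}
Both statements need only be checked when $\|(H-E)u\|\le\tau\|u\|$. By \eqref{gri}, at least half of the norm of such a $u$ lies in the cores. Also $\|\nabla u\|\le C\|u\|$. Counting Neumann eigenvalues of the cells in the cores gives $\nu_s\le C\ell^d$.

For \eqref{obs}, apply \eqref{UC} to the cell of the cores on which $u$ is largest, with $x_0$ a site at distance $t$ from its representative. Here $Q\le CR\le CY^{151/150}$, so $Q^{4/3}\log Q=o(Y^{1.35})$.
\end{proof}

\subsection{Finding a site that matters}\label{sec:special}

We use changes of two types. In type I the {\it box} of a site $i$ is its cell, and only good sites are {\it admissible}. In type II the box of $i$ is $\Lambda_K(i)$, and all sites are admissible. The scattering operator of a change in the box of $i$ is always formed with $G_{\ell,i}$.

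Let $\omega\in\cE_{s+1}$ and let $u$ be $(s+1)$-live. An admissible site $j$ with
\begin{equation}\label{middle}
t_s+Y/4\le\dd(j)\le t_s+3Y/4
\end{equation}
is {\it special} (for the given type) if there are a number $\mm>0$ and a change in the box of $j$ such that
\begin{equation}\label{spec}
|\ip u{Tu}|\ge e^{-\sqrt\ell}\mm^2,\qquad M_u(t_{s+1})\le e^{-\ell}\mm,\qquad\|Uu\|\le\mm .
\end{equation}
The last bound is required for every change $U$ in the box of an admissible site $i$ with $\dd(i)\ge\dd(j)$.

\begin{proposition}\label{exists}
If $\omega\in\cE_{s+1}$, every $(s+1)$-live function has a special site of type I or II.
\end{proposition}

We look for a point at which $u$ is dominated by an exponential decaying along a coordinate axis, and near which there are no smaller resonances. The following lemma lets us move such a point.

\begin{lemma}\label{select}
Let $D$ be large. Let $u$ be a solution on the cells with $|(i-y)_1|\le10D$ and $|i-y|\le D^3$, and suppose that $\|u\|_i\le\exp(D^{5/4})\|u\|_y\neq0$ on them. Let $t$ be an integer with $|t-y_1|\le D$. Then there are a site $z$ and a number $|N|\le2D^{0.375}$ such that
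\[
|z_1-t|\le D^{0.975},\qquad|z-y|\le D^{2.4},\qquad\|u\|_z\ge\exp(-D^{1.35})\|u\|_y,
\]
and
\begin{equation}\label{contact}
\|u\|_i\le e^{2-N(i-z)_1}\|u\|_z\qquad\text{for }|i-z|\le D^{0.3}.
\end{equation}
Suppose in addition that $|N|$ exceeds a large constant, and that $\mathcal G$ meets every run of $\lfloor|N|^{1/16}\rfloor$ sites within distance $D^{1/2}$ of $z$. Then $u$ is $e^{-r_0|N|/2}$-lopsided at some $j\in\mathcal G$ with $|j-z|\le D^{1/2}$ and $w_j(u)\ge e^{-D}\|u\|_z$.
\end{lemma}

\begin{proof}
Let $x_0=(t,y')$. By \eqref{UC}, $\|u\|_{x_0}\ge\exp(-CD^{4/3}\log D)\|u\|_y$. Let $z$ maximize
\[
\log\|u\|_i-D^{-0.6}(i_1-t)^2-D^{-1}|i-x_0| .
\]
Comparison with $i=x_0$ gives the three bounds on $z$. With $N=2D^{-0.6}(t-z_1)$, maximality gives
\[
\|u\|_i\le\|u\|_z\exp\big(-N(i-z)_1+D^{-0.6}|i-z|^2+D^{-1}|i-z|\big).
\]
This implies \eqref{contact}. For $|i-z|\le3|N|^{5/4}$ the last two terms in the exponent add up to at most $|N|$. By \eqref{UC} with $Q$ of order one, $w_z(u)\ge e^{-C|N|}\|u\|_z$. So Lemma~\ref{fast}, centred at $z$, applies to a multiple of $u$ with a fixed $C_0$.
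\end{proof}

\begin{proof}[Proof of Proposition~\ref{exists}]
Write $M=M_u$ and $t^*=t_s+\lfloor Y/2\rfloor$. By \eqref{obs} and liveness, $\|u\|\le\exp(Y^{1.35})M(t^*)$. Let $t^0$ maximize $\log M(t)-Y^{-0.6}(t-t^*)^2$ over the integers in $[t_s,t_{s+1}]$. Then $|t^0-t^*|\le Y^{0.975}$. With $N=2Y^{-0.6}(t^*-t^0)$ we have
\begin{equation}\label{top}
M(t)\le M(t^0)\exp\big(-N(t-t^0)+Y^{-0.6}(t-t^0)^2\big)\qquad(t_s\le t\le t_{s+1}).
\end{equation}
Here $N\le2Y^{0.375}$, and $N\ge-Y^{-0.6}$ because $M$ is non-increasing. Let $z$ be a site at which $M(t^0)$ is attained. By \eqref{decay2}, $t^0\le\dd(z)<t^0+\ell$.

\smallskip
{\it Step 1: the case $N>\rho_{n-1}^{40}$.} Now $\dd(z)=t^0$. Put $S=N^{5/4}$. For $|t-t^0|\le10S$, \eqref{top} gives $M(t)\le M(t^0)e^{N-N(t-t^0)}$. Define
\[
\vartheta(t)=N(t-t^0)-C_2N^{-3/2}(t-t^0)^2 .
\]
Let $Z$ be the maximum of $w_i(e^{\vartheta((x-\mathbf c)\cdot e)}u)$ over all sites with $|\dd(i)-t^0|\le10S$ and all $e$ which are outward at $i$. By \eqref{UC} at $z$, we have $Z\ge e^{-CN}M(t^0)$. If $C_2$ is a large constant, the maximum is therefore attained at a pair $(z',e)$ with $t'=\dd(z')$ within $S$ of $t^0$.

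Apply Lemma~\ref{fast} to $e^{\vartheta(t')}u/Z$, centred at $z'$, in the direction $e$, with $C_1\ge2C_2$ and with slope $\vartheta'(t')=N+O(N^{-1/4})$. Its upper bound holds because $\|u\|_i\le M(t'+(i-z')\cdot e)$. By \eqref{run} we may take the good sites as $\mathcal G$. From \eqref{half} we obtain a good site $j$ such that, with $t''=(j-\mathbf c)\cdot e$,
\[
\dd(j)\geq t'',\qquad|t''-t^0|\le3S,\qquad w_j(u)\ge cN^{-d}Z\,e^{-\vartheta(t''-\dm)}.
\]

Let $t''\le\dd(i)\le t^0+10S$, and let $e'$ be outward at $i$. By the definition of $Z$, the part of $\|u\|_{i,a}$ which comes from $(x-\mathbf c)\cdot e'\ge t''-\dm+r_0$ is at most $CN^de^{-r_0N/2}w_j(u)$. If $\dd(i)>t''$, this part is the whole norm. The sites further out satisfy
\[
w_i(u)\le CM(t^0+10S)\le e^{-NS}w_j(u).
\]
Among the good sites with $\dd\ge t''$, let $j^*$ maximize $w_i(u)$. These estimates show that $\dd(j^*)=t''$ and that $u$ is $CN^de^{-r_0N/2}$-lopsided at $j^*$. By Lemma~\ref{born} and \eqref{decay2}, $j^*$ is special of type I with $\mm=Cw_{j^*}(u)$.

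\smallskip
{\it Step 2: descent.} Assume from now on that $N\le\rho_{n-1}^{40}$. Let the first axis be parallel to an outward direction at $z$. Put $D_k=\rho_{k-1}^{200}$. Call $y$ a {\it contact point of level $k$} if the following two conditions hold.
\begin{itemize}
\item All sites within distance $\rho_k^{100}$ of $y$ are regular at the levels $k,\dots,n$.
\item For some $|N'|\le\rho_{k-1}^{40}$, we have $\|u\|_i\le e^{2-N'(i-y)_1}\|u\|_y$ for $|i-y|\le2D_k^3$.
\end{itemize}
By \eqref{top}, $z$ is a contact point of level $n$.

Let $y$ be a contact point of level $k>k_0$. Lemma~\ref{select} applies with $D=D_k$. Choose $t$ at distance at least $D/(2J)$ from the first coordinates of the centres of the $J$ cubes in the definition of $k$-regularity of $y$. All sites within $D^{1/2}=\rho_{k-1}^{100}$ of the resulting point are then regular at the levels $k-1,\dots,n$.

If the new slope is at most $\rho_{k-2}^{40}$ in modulus, we have a contact point of level $k-1$ and we continue. Otherwise \eqref{run}, the last part of Lemma~\ref{select} and Lemma~\ref{born} apply, provided $k_0$ is large. They give a good site $j$ and a change of $\omega_j$ with
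\begin{equation}\label{gain}
|\ip u{Tu}|\ge\exp(-3D_k^{1.35})\|u\|_y^2 ,
\end{equation}
and we stop.

\smallskip
{\it Step 3: the lowest level.} Suppose that we reach a contact point $y$ of level $k_0$. Put $\rho=\rho_{k_0}$ and $D=D_{k_0}=\rho^{0.1}$, and orient the first axis so that $N'\ge0$. Replace $\omega$ by $\omega^\circ$ on the slab
\[
D/2\le(i-y)_1\le3D/2,\qquad|i-y|\le D^3 .
\]
Call this change $U_1$. It satisfies $\|U_1u\|\le CD^{3d}\|u\|_y$.

After the change, every cube of side $3\lceil\log\rho\rceil$ in $\Lambda_\rho(y)$ still contains a defect. If $\delta_0$ is small, Corollary~\ref{gapped} and \eqref{CT} apply to $\Lambda_\rho(y)$. Let $g$ and $g_0$ be the compressions of $G_{\ell,y}$ and $G_{\rho,y}$ to $\Lambda_{\rho/4}(y)$. After the change they become $g^1=(1+gU_1)^{-1}g$ and $g_0^1=(1+g_0U_1)^{-1}g_0$. The operator $(1+g_0U_1)^{-1}=1-g_0^1U_1$ has norm at most $\rho$. So \eqref{nest} gives $\|g^1-g_0^1\|\le e^{-m\rho/3}$, and hence
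\[
\|\chi_ig^1\chi_j\|\le\rho\exp(-D^{-0.1}|i-j|).
\]
It follows that $u'=u-g^1U_1u$ has $\|u'\|_y\ge\|u\|_y/2$ and satisfies the hypothesis of Lemma~\ref{select} in the changed medium. Apply that lemma with $t=y_1+D$. We get a point $z''$ and a slope $N''$.

The medium is $\omega^\circ$ within distance $D/3$ of $z''$. By the cut-off identity, the compression of $g^1-G^\circ$ to $\Lambda_{D/4}(z'')$ is $O(\delta_0+\rho^Ce^{-cD})$.

We now fix the constants. Let $A$ exceed by one the norms of the resolvents at $E_0$ of all single-site changes of $\omega^\circ$. Choose $N_0$ so that the last part of Lemma~\ref{select} and Lemma~\ref{born}, with this $A$, apply when $|N''|\ge N_0$. Take $K_0$ and $\eps_0$ from Corollary~\ref{slow}. Then take $k_0$ large and $\delta_0$ small. The scattering operators of single-site changes, and of modifications in $\Lambda_{K_0}(z'')$, are then as close as we wish to those for $H^\circ$.

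If $|N''|\ge N_0$ we use those two lemmas with $\mathcal G=\Z^d$. Otherwise we use \eqref{contact} and Corollary~\ref{slow}. In both cases a second change satisfies $|\ip{u'}{T_{2|1}u'}|\ge\frac14e^{-2D}\|u'\|_{z''}^2$. By \eqref{add}, either the first change or the combined change satisfies \eqref{gain} with $k=k_0$. Both lie in the box $\Lambda_K(y)$, and we put $j=y$.

\smallskip
{\it Step 4.} In Steps 2 and 3 we have moved by at most $3\ell^{0.3}$ from $z$. The site $j$ and its change satisfy $|\ip u{Tu}|\ge\exp(-\ell^{0.2})M(t^0)^2$. Put $\mm=C_KM(t^0-\lceil4\ell^{0.3}\rceil)$. Since $N\le\ell^{0.02}$, \eqref{top} gives $\mm\le\exp(\ell^{0.4})M(t^0)$. Together with \eqref{decay2}, this shows that $j$ is special of type II.
\end{proof}

\subsection{Removing the resonances}

The next lemma says that all resonances can survive a set of distant changes only if the responses add up to almost zero.

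\begin{lemma}\label{sum}
Let $\omega\in\cE_{s+1}$ with $\nu_s(\omega)=k$, and let $u$ be $(s+1)$-live. Let $\omega'$ arise from $\omega$ by changes $U_i$ in the boxes of sites $i$ which satisfy \eqref{middle} and are more than $10\ell$ apart. Suppose that $\|U_iu\|\le\mm$ for all $i$ and that $M_u(t_{s+1})\le e^{-\ell}\mm$. If $\nu_{s+1}(\omega')\ge k$, then
\[
\Big|\sum_i\ip u{T_iu}\Big|\le e^{-m\ell/2}\mm^2 .
\]
\end{lemma}

\begin{proof}
Let $H$ and $H'$ belong to $\omega$ and $\omega'$. The sites $i$ are strong, so $\|T_i\psi\|\le e^{2\ell^\beta}\|U_i\psi\|$ for all $\psi$. Let $\mathcal V$ be a $k$-dimensional space of $(s+1)$-live functions for $\omega'$. For $v\in\mathcal V$ put
\[
\hat v=v+\sum_i\zeta_iG_{\ell,i}U_iv,
\]
where $G_{\ell,i}$ belongs to $\omega$ and $\zeta_i$ is the cut-off for $\Lambda_\ell(i)$. Then $\hat v=v$ on $\Omega_{s+1}$, and $U_iv=T_i\hat v$. With $f=(H-E)u$ and $f'=(H'-E)v$ we have $(H-E)\hat v=f'+g$, where $g$ is supported in $\Omega_s$ and
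\[
\|g\|\le e^{-4m\ell/5}\max_i\|U_iv\| .
\]

Consider the functions $\psi=au-\hat v$ with $(a,v)\in\R\times\mathcal V$. Their sources $h=(H-E)\psi=af-f'-g$ are supported in $\Omega_s$. Since $\nu_s(\omega)=k$, there is $(a,v)\ne0$ with
\[
\|\psi\|_{L^2(\Omega_s)}\le\|h\|/\tau .
\]
For this pair, \eqref{decay} gives $\|\psi\|_{L^2(\Omega_{s+1})}\le e^{2\ell^\beta}\|h\|$. Using $\hat v=au-\psi$ we find
\[
\|f\|\le e^{-m\ell}\mm,\qquad\|f'\|\le|a|e^{-m\ell}\mm+\tau e^{2\ell^\beta}\|h\|,\qquad\|g\|\le e^{-3m\ell/4}\big(|a|\mm+\|h\|/\tau\big).
\]
The terms containing $\|h\|$ can be absorbed. Hence $\|h\|\le C|a|e^{-3m\ell/4}\mm$, and
\[
\|\psi\|_{L^2(\Omega_s)}\le|a|e^{-2m\ell/3}\mm .
\]

If $a=0$, then $\hat v=0$ by \eqref{obs}. Then $U_iv=T_i\hat v=0$ for all $i$, so $v=0$, which is excluded. We may therefore take $a=1$. Green's formula gives
\[
\ip{f'}u-\ip vf=\sum_i\ip{U_iv}u=\sum_i\ip u{T_iu}-\sum_i\ip\psi{T_iu}.
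\]
The left side is at most $e^{-m\ell}\mm^2$ in modulus. The last sum is at most $CL^de^{2\ell^\beta-2m\ell/3}\mm^2$.
\end{proof}

For $k\ge1$ define the disjoint events
\[
\mathcal A=\cE_{s+1}\cap\{\nu_s=\nu_{s+1}=k\},\qquad\mathcal B=\cE_s\cap\{\nu_s\ge k>\nu_{s+1}\}.
\]
The following bound takes the place of Sperner's lemma.

\begin{lemma}\label{count}
$\PP(\mathcal A)\le C\ell^d\,\PP(\mathcal B)$.
\end{lemma}

\begin{proof}
Let $\omega\in\mathcal A$, and let $\omega'$ arise from it by a change in the box of one site satisfying \eqref{middle}. Then $\omega'\in\cE_s$, by the definition of strong sites. Moreover $\nu_s(\omega')\ge k$. To see this, cut off the $(s+1)$-live functions of $\omega$ so that they vanish beyond $\dd=t_s+Y/8$. By \eqref{decay2} this map is injective and the results are $s$-live for $\omega'$. Thus $\omega'\in\mathcal B$ as soon as $\nu_{s+1}(\omega')<k$.

Divide the sites satisfying \eqref{middle} into $C\ell^d$ classes, each with mutual distances greater than $10\ell$. By Proposition~\ref{exists}, it suffices to bound the probability of those $\omega\in\mathcal A$ which have a special site of a given type in a given class. Condition on all variables outside the boxes of this class. This determines which sites of the class are admissible. Order them so that $\dd$ is non-decreasing.

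Call an admissible site $j$ of the class a {\it candidate} for $\omega$ if there is a {\it witness} $\tilde\omega\in\mathcal A$ with two properties:
\begin{itemize}
\item $j$ is special for some $(s+1)$-live function $u$ of $\tilde\omega$;
\item $\tilde\omega$ differs from $\omega$ only in boxes of admissible sites $i$ of the class with $\dd(i)\ge\dd(j)$.
\end{itemize}
Each $\omega$ under consideration has a candidate, with itself as witness. Let $j(\omega)$ be the first candidate, and fix a witness $\tilde\omega$ for it.

Refill the box of $j(\omega)$ in $\omega$ in two ways: as in $\tilde\omega$, and as after the change in \eqref{spec}. Compare both configurations with $\tilde\omega$ by Lemma~\ref{sum}. The two sums $\sum_i\ip u{T_iu}$ differ by at least $e^{-\sqrt\ell}\mm^2>2e^{-m\ell/2}\mm^2$. So one of the two configurations has $\nu_{s+1}<k$ and lies in $\mathcal B$. Call it $\Psi(\omega)$.

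We claim that $\Psi(\omega)$ determines $j(\omega)$. Suppose that $\Psi(\omega_1)=\Psi(\omega_2)$ and that $j_1=j(\omega_1)$ precedes $j_2=j(\omega_2)$. Then $\omega_1$ and $\omega_2$ differ only in the boxes of $j_1$ and $j_2$. A witness for $j_1$ and $\omega_1$ is therefore also a witness for $j_1$ and $\omega_2$. This contradicts the minimality of $j_2$.

Hence all preimages of a configuration agree with it outside one box. Their total probability is at most $(\min_{a\in\cS}\mu(\{a\}))^{-(2K+1)^d}$ times its own.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Put $p_{s,k}=\PP(\cE_s\cap\{\nu_s\ge k\})$. Then $\PP(\mathcal A)+\PP(\mathcal B)\le p_{s,k}$ and $p_{s+1,k}\le\PP(\mathcal A)+p_{s,k+1}$. Lemma~\ref{count} gives
\[
p_{s+1,k}\le(1-c\ell^{-d})p_{s,k}+p_{s,k+1}.
\]
By Lemma~\ref{apriori}, $p_{s,k}=0$ for $k>C\ell^d$. Therefore
\[
p_{s_*,1}\le\sum_{k\le C\ell^d}\binom{s_*}k(1-c\ell^{-d})^{s_*-k}\le\exp(-c\ell^{d+2}).
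\]
The sum of these bounds over the at most $(2L+1)^{dJ'}$ positions of the cores is less than $e^{-\ell}$.

It remains to consider $\omega\in\cE_{s_*}$ with $\nu_{s_*}=0$. Write $\Omega=\Omega_{s_*}$. By \eqref{obs}, an eigenfunction with eigenvalue $E$ cannot vanish on $\Omega$, so it would be live. Hence $G=(H-E)^{-1}$ exists, and $\|1_\Omega G1_\Omega\|\le1/\tau$. Now \eqref{obs} bounds $\|G1_\Omega\|$, which equals $\|1_\Omega G\|$. A second application of \eqref{obs} gives
\[
\|G\|\le\exp(2Y^{1.35})\le e^{L^\beta}.\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:concl}

\subsection{The multi-scale analysis}

The deterministic step is of the usual kind \cite{vDK,St}. We include it because our scales grow faster than is customary.

\begin{lemma}\label{det}
Let $\ell^\alpha\le L\le\ell^{\alpha\gamma}$ and $\ell^{-1/4}\le m'\le1/2$, with $\ell$ large depending on $J'$. Suppose that $\|G_{L,0}\|\le e^{L^\beta}$, and that the sites $x$ for which $\Lambda_\ell(x)$ is not $m'$-good are covered by $J'$ cubes of radius $5\ell$. Then $\Lambda_L(0)$ is $(m'-\ell^{-1/2})$-good.
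\end{lemma}

\begin{proof}
Let $u=G_{L,0}f$, where $f$ has norm one and is supported in the cell $j$. Put $M(t)=\max_{|i-j|\ge t}\|u\|_i$ and $m''=m'-C\ell^{-1}\log\ell$. Call an interval $[a,b]$ with $a>2\ell$ clean if $\Lambda_\ell(x)$ is $m'$-good whenever $|x-j|\in[a,b]$. For $|i-j|=t\in[a,b]$, iteration of \eqref{gri} gives
\[
\|u\|_i\le e^{-m''(t-a)}M(a-\ell)+e^{-m''(b-t)}M(b).
\]
A cut-off at $t=b-\lceil\sqrt L\,\rceil$ gives $M(b)\le e^{2L^\beta}\max_{|i-j|=t}\|u\|_i$. Absorbing the term with $M(b)$, we obtain
\[
M(b)\le e^{-m''(b-a)+2\sqrt L}M(a-\ell).
\]
If $b-a<\sqrt L+2$, this bound is trivial. Up to a total length $CJ'\ell$, the range $[0,|i-j|]$ consists of at most $J'+1$ clean intervals which are at least $\ell$ apart. Hence $\|u\|_i\le\exp(-m''|i-j|+CJ'\sqrt L)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wegner}]
Recall that $\alpha=\gamma^{n_1}$. Put $m_k=c(\log\rho_{n_1})^{-d-2}$ for $k<n_1$, and $m_{k+n_1}=m_k-\rho_k^{-1/2}$. Let $m=m_0/2$. For large $\rho_0$ we have $m_k\ge m\ge\rho_0^{-1/4}$ for all $k$.

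Take $\delta_0$ and $n_0$ from Proposition~\ref{step} with $J'=J$. Choose $\delta<\delta_0/3$ so small that, for $k<n_0+n_1$, a gapped cube of radius $\rho_k$ has its spectrum above $E_0+3\delta+c(\log\rho_k)^{-d-2}$. Fix $E$ with $|E-E_0|\le3\delta$. We claim that
\[
\PP\big(\Lambda_{\rho_k}(0)\text{ is not $m_k$-good}\big)\le\rho_k^{-p_0}\qquad\text{for all }k .
\]

For $k<n_1$ this follows from Corollary~\ref{gapped} and \eqref{CT}. For $k\ge n_1$ let $L=\rho_k$ and $\ell=\rho_{k-n_1}$, so that $L=\ell^\alpha$. The bound $\|G_{L,0}\|\le e^{L^\beta}$ fails with probability at most $2L^{-2p_0}$. This follows from Corollary~\ref{gapped} if $k<n_0+n_1$, and from Proposition~\ref{step} and the induction hypothesis otherwise. The covering hypothesis of Lemma~\ref{det}, with $J'=J$ and $m'=m_{k-n_1}$, fails with probability at most $(CL^d\ell^{-p_0})^J\le L^{-2p_0}$. The claim follows.

Thus \eqref{hyp} holds for all $n$. Every large $L$ lies in some interval $[\rho_n^\alpha,\rho_n^{\alpha\gamma}]$. Apply Proposition~\ref{step} and Lemma~\ref{det} once more, with $J'$ as large as we please. For every $p$ and all large $L$, uniformly in $|E-E_0|\le3\delta$, we obtain
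\begin{equation}\label{final}
\PP\big(\Lambda_L(0)\text{ is not $(m/2)$-good}\big)\le L^{-p}.
\end{equation}
This contains Theorem~\ref{wegner}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use the variable energy multiscale analysis of \cite{St} and \cite[Theorem 3.1]{DaS}, in the form recalled in \cite[Section 5.1]{KLNS}. Its structural hypotheses are independence of disjoint cubes, Weyl bounds, the geometric resolvent inequality and the eigenfunction decay inequality. They hold for \eqref{H} with periodic boundary conditions. Given $p$, it yields pure point spectrum, exponential decay and \eqref{dl} on an interval, provided two further conditions hold.
\begin{itemize}
\item[(i)] For some $\Theta<1/2$, a sufficiently large exponent $p'$ and all large $L$, the spectrum in a cube of side $L$ is within $e^{-L^\Theta}$ of a given energy with probability at most $L^{-p'}$.
\item[(ii)] At one sufficiently large scale $L$, with probability at least $1-L^{-p'}$, the resolvent from the inner third of the cube to its boundary is exponentially small for all energies in the interval.
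\end{itemize}
Condition (i) is Theorem~\ref{wegner}. By \eqref{final} and the resolvent identity, (ii) holds on the interval of radius $e^{-L}$ around any $E\in I$. Finitely many such intervals cover $I$. Theorem~\ref{special} is a special case.
\end{proof}

\subsection{Related results and problems}

(i) We expect that no coupling $\lambda\ne0$ has to be excluded, but we have not proved this. The set $\mathcal X$ enters only through Theorem~\ref{liouville}, so Theorem~\ref{main} holds for every $\lambda$ for which that Liouville property holds along each axis. Lemma~\ref{generic} says that one defect converts every decaying Floquet mode into the positive one. It plays the role that irreducibility of the Fermi surface plays in the work of Kuchment and Vainberg \cite{KV} on embedded eigenvalues.

(ii) Theorem~\ref{main} complements the main theorem of \cite{KLNS} and does not contain it. That theorem allows $q$ to change sign, and gives sub-exponential decay where \eqref{dl} gives all moments. We use the sign of $q$ in Lemmas~\ref{mirror}, \ref{generic} and \ref{born}. For a sign-changing $q$, a rapidly decaying solution can have $\int q_{j,a}u^2=0$ at the dominant position, and we do not know how to handle discrete $\mu$ in that case.

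(iii) The product structure of the support of $\mu$ is used in Lemma~\ref{fast}, to move a bubble along an axis without changing its other coordinates. Localization for an arbitrary law whose support contains the corners remains open.

\end{document}
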